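# A Constant-Factor Approximation for Capacitated k-Median with Arbitrary Hard Capacities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time constant-factor approximation for capacitated $k$-median in arbitrary metric spaces. Every facility has its own capacity and can be opened only once. Neither the capacities nor the bound $k$ are violated. The best previously published ratio is $O(\log k)$.

The proof uses linear programming prices to convert different capacities into a common unit. A new algorithm for flows modulo one then determines approximate positions for most facilities, and local search selects the facilities themselves. As a consequence, we also obtain a constant-factor approximation for least-squares clustering into equally large clusters.

## 1 Introduction

This paper shows that clustering under capacity constraints can be approximated within a constant factor in polynomial time, with the number $k$ of clusters part of the input.

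Our starting point is the work of Fiedler and Gritzmann [10] on weight-constrained clustering. Their coresets transfer an approximation guarantee from a compressed data set to the original one, and coresets for capacitated clustering have since become nearly linear in $k$ [23]. Compression does not, however, supply the approximation algorithm that is to be run afterwards. When $k$ is large, finding such an algorithm is the central difficulty.

If arbitrary weights are prescribed for freely movable clusters, deciding whether the optimum is zero contains 3-Partition. Hence one must either tie the bounds to the sites or make them equal. The first choice leads to *capacitated $k$-median*, whose approximability has been open since the work of Charikar, Guha, Tardos and Shmoys [5].

Tree embeddings give the ratio $O(\log k)$ [1]. Constant ratios are known if the capacities [3, 9] or the number of facilities [8, 15, 16] may be exceeded by a factor $1+\epsilon$, or if the running time may be exponential in $k$ [1, 7]. A constant ratio without such concessions is still listed as open in [6, 8]. We obtain it for arbitrary hard capacities.

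Several ingredients have predecessors. We use the ellipsoid method in the round-or-cut manner of [2, 4, 15]. Our local search and its analysis adapt those of [18, 21], and the radii in Section 7.2 follow [19]. The growth arguments are inspired by moats [11], by the width potential in [12], and by vortex ball constructions [14].

Section 2 states the results. Section 3 shows how surplus facilities are removed, and Section 4 introduces the prices. Section 5 treats flows modulo one, and Sections 6 and 7 turn such flows into clusterings. Section 8 deals with least squares, and Section 9 lists remaining questions.

## 2 Notation, background, and main results

Let $(X,d)$ be a rational pseudometric space with $n$ points, each of which is a *client* or a *facility*. Let $\omega$ be the indicator vector of the clients. Facility $i$ has a capacity $\kappa_i\in[n]$.

A *solution* consists of a set $S$ of open facilities and an assignment of the clients to $S$ with loads $q_i\le\kappa_i$. Its cost is the total assignment distance. We allow fractional assignments, since they can be made integral at no cost. *Shipping* an amount $m$ from $x$ to $y$ costs $m\,d(x,y)$. Let OPT be the least cost subject to $|S|\le k$.

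**Theorem 2.1.** *There are a constant $\alpha$ and a randomized polynomial-time algorithm that, for every feasible instance, returns with high probability a solution with at most $k$ facilities and cost at most $\alpha\cdot\mathrm{OPT}$.*

The main work concerns solutions from which no facility can be saved cheaply. Let $K$ be a sufficiently large absolute constant. A solution is *$T$-stable* if every solution with fewer facilities costs at least $KT$ more.

**Theorem 2.2.** *Let $B,T>0$ be given, and let $S^*$ be an unknown $T$-stable solution of cost at most $B$. A solution with cost $O(B)$ and at most $|S^*|+O(B/T)$ facilities can be found in randomized time polynomial in the input size, $B/T$ and $T/B$.*

For the objective of [10], let $\lambda^+$ and $\lambda^-$ be the largest and smallest eigenvalue of the matrices defining the cluster norms.

**Corollary 2.3.** *Least-squares clustering of $n$ points into $k$ clusters of size $n/k$ has a randomized polynomial-time $O(1)$-approximation in arbitrary dimension. The anisotropic version has an $O(\lambda^+/\lambda^-)$-approximation.*

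All $O$-constants are absolute. For a vector $a$ we write $a(Y)=\sum_{v\in Y}a(v)$. Open and closed balls are $B(v,r)$ and $B[v,r]$. Given a metric and a 1-Lipschitz function $h\ge0$, put
$$P_h(a)=\max\{\langle\varphi,a\rangle:\ 0\le\varphi\le h,\ \varphi\text{ is 1-Lipschitz}\}.$$
This functional is monotone and subadditive. By duality, it is the least cost of shipping $a^+$ into $a^-$ when a unit at $v$ may instead be discarded for $h(v)$. For integer $a$, the optimum is a matching of units.

We use two standard tools. The first is our only use of randomness.

**Proposition 2.4** ([20]). *In a graph with polynomially bounded integer edge weights, a perfect matching of prescribed weight can be found in randomized polynomial time, if one exists.*

**Proposition 2.5** ([13, Section 6.4]). *Let $p^*$ be an unknown point. Suppose a polynomial-time routine, given a rational point $\bar p$, either succeeds or returns a linear inequality satisfied by $p^*$ and violated by $\bar p$. If these inequalities have polynomial encoding length, independent of $\bar p$, then polynomially many calls lead to success.*

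## 3 Pivots and the removal of surplus facilities

We will restrict the open facilities by means of *slots*. Each slot has a cost in $[0,\infty]$ for each facility. Let $F(S)$ be the least cost of matching the members of $S$ to distinct slots.

A *pivot* at $v\in X$ turns a set $S$ with integer loads $q$ into a set $S'$ with feasible integer loads $q'$ of the same total. Some members of $S$ are paired with distinct members of $S'$, possibly with themselves. A pair $(a,o)$ ships $\min\{q_a,q'_o\}$ directly, and all other load travels through $v$. The *value* of the pivot is its shipping cost plus $F(S')$.

**Lemma 3.1.** *If the least value of a pivot is at most $Z$, it can be attained up to an additive error $Z/N$ in randomized time polynomial in the input size and $N$.*

*Proof.* Let each $a\in S$ send one unit of flow to a sink, either directly or through a facility and then a slot. An additional source feeds the unpaired members of $S'$. Facilities and slots have capacity one. Arcs entering a facility $o$ have one parallel copy for each value of $q'_o$. Each arc records its cost and its change of load.

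Pivots are the integral flows whose total change of load is zero. The usual transformation turns these flows into bipartite perfect matchings. Round the costs to a polynomial grid, encode cost and change of load in one weight, and apply Proposition 2.4 for every possible total cost. ∎

**Lemma 3.2.** *Let $S,S_1$ be solutions whose costs sum to at most $C$, with $|S|-|S_1|\ge\Delta\ge1$. Then some pivot of shipping cost $O(C/\Delta)$ reduces $|S|$ by one.*

*Proof.* At cost at most $C$, we can ship the entire loads of $S\setminus S_1$ to $S_1\setminus S$ and to spare capacity in $S\cap S_1$. We take the support to be a forest and regard each shipment to spare capacity as a pendant edge.

First discard every $a\in S\setminus S_1$ that has an edge of cost above $C/\Delta$. Then work from the leaves upwards and split off subtrees of cost in $(C/\Delta,3C/\Delta]$, each at a single vertex. A split vertex of $S\setminus S_1$ is discarded, and one of $S_1\setminus S$ is counted in both pieces. There are fewer than $\Delta$ operations. Hence some piece of cost at most $3C/\Delta$ has more vertices in $S\setminus S_1$ than in $S_1\setminus S$.

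In this piece, take a minimal set $J\subseteq S\setminus S_1$ with fewer than $|J|$ neighbors in $S_1\setminus S$. It has $|J|-1$ such neighbors, each adjacent to at least two members of $J$. As we are in a forest, these neighbors can be viewed as the edges of a tree on $J$. Each such edge receives a flow from both its ends.

We shrink this tree. Let $f_a$ be the flow that $a$ sends to its remaining edges. We maintain that $q_a-f_a$ units arriving at $a$ can be absorbed in spare capacity reserved for $a$.

Choose the smallest remaining flow $w$, say from $a$ into the edge $e$. Let $b$ be a leaf on the other side of $e$, and let $o$ be the facility forming its edge. Then $\kappa_o\ge f_b+w$. The vertex $b$ can absorb $w$ units:

- If $q_b-f_b\ge w$, its reserved capacity suffices.
- Otherwise $q_b<2f_b$ and $q_b<\kappa_o$, and replacing $b$ by $o$ creates the missing capacity.

Delete $e$ and the side containing $b$, and reserve this capacity for $a$. Since $w$ is minimal, the route from $a$ to $b$ and the replacement cost at most a constant times the cost of the deleted edges.

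The last vertex $a$ has $f_a=0$. It can therefore be closed by a pivot at $a$. ∎

*Proof of Theorem 2.1 from Theorem 2.2.* If $\mathrm{OPT}=0$, each location uses its own largest facilities. Otherwise guess $B\in[\mathrm{OPT},2\,\mathrm{OPT}]$, and try $T=2^jB/n$ up to a large constant times $B$. We keep the best feasible output.

Let $S_T$ minimize $\operatorname{cost}(S)+KT|S|$. This solution is $T$-stable and has at most $k+B/T$ facilities. If
$$|S_T|>k-B/T,\tag{1}$$
then its cost is $O(B)$. Theorem 2.2 then gives cost $O(B)$ with $k+O(B/T)$ facilities. Condition (1) holds for the smallest $T$. If it holds for the largest, the surplus is below one and we are done.

Otherwise (1) holds for some $T$ and fails for $2T$. Then $\Delta=k-|S_{2T}|\ge B/(2T)$, and $S_{2T}$ costs $O(T\Delta)$. While our solution $S$ has more than $k$ facilities, apply Lemmas 3.2 and 3.1 with $|S|-1$ free slots. This removes a facility and raises the current cost $C$ by $O(CT/B+T)$. After $O(B/T)$ steps the cost is still $O(B)$. ∎

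Sections 4–7 prove Theorem 2.2.

## 4 Prices and stable solutions

Consider the linear program that assigns all clients, with loads $0\le\lambda_i\le\kappa_i$, and minimizes the assignment cost plus $T\sum_i\lambda_i/\kappa_i$. Duality gives a $(1/T)$-Lipschitz *price* $\rho:X\to[1/n,\infty)$ with the following properties.

- *Large* facilities, those with $\rho_i\kappa_i>1$, have $\lambda_i=\kappa_i$.
- *Small* facilities, those with $\rho_i\kappa_i<1$, have $\lambda_i=0$.
- Every shipment of the optimum has *reduced length* zero, where $\hat d(x,y)=d(x,y)-T(\rho_x-\rho_y)$.

The lower bound on $\rho$ is obtained by truncation, which preserves these properties. The reduced length lies between $0$ and $2d$ and obeys the triangle inequality.

Given a solution with loads $q$, a *comparison plan* $\pi$ ships $(q-\lambda)^+$ onto $(\lambda-q)^+$. Going through the clients gives a plan whose reduced cost is at most twice the cost of the solution. The sources of $\pi$ are open and not large. Its sinks are not small.

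With $b_i=(\rho_i\kappa_i-1)^+$, define the *waste* of facility $i$ by
$$s_i=\mathbf 1_{i\in S}+b_i-\rho_iq_i\ \ge0.$$
It accounts for unused capacity, for open small facilities, and for closed large ones. The next lemma shows that concentrated waste allows a facility to be saved.

**Lemma 4.1.** *There are constants $\delta,\gamma>0$ with the following property. Let $Y$ be a set of facilities within distance $\delta T\rho_v$ of a point $v$, with $s(Y)\ge1.9$. Suppose the pairs of $\pi$ with an end in $Y$ have total reduced cost at most $\gamma T$. Then the number of open facilities can be reduced at cost $O(T)$. One open small facility $a_0\in Y$ may be prescribed to be closed.*

*Proof.* Take $\delta$ small and $\gamma=\delta^2$, and put $u=1/\rho_v$. Let $I$ be the set of open small facilities in $Y$, and $J$ the set of closed large ones. By shrinking $Y$, we may assume $s(I)\le3$.

Call a pair of $\pi$ with an end in $Y$ *short* if its reduced length is at most $\delta T/u$. The other pairs with an end in $Y$ carry at most $\delta u$ in total. Let $\mathcal A$ consist of the sources of short pairs and the open non-large members of $Y$. Let $\mathcal O\supseteq J$ consist of the closed sinks of short pairs.

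For $a\in\mathcal A$ and every sink $o$ of a short pair,
$$\kappa_a\le1/\rho_a\le(1+2\delta)u,\qquad \kappa_o\ge1/\rho_o\ge(1-2\delta)u.$$
Moreover, $q_ad(a,v)=O(T)$ and $u\,d(o,v)=O(T)$. The waste of a large facility $i$ is at most $\rho_i$ times its inflow, so $\mathcal A\neq\emptyset$. If $a_0$ is not prescribed, choose it in $\mathcal A$.

If short pairs carry at least $3u$ to open facilities, we close $a_0$ and use that spare capacity. So assume they carry less.

On the short pairs with closed sinks, $x_{ao}=\pi_{ao}\min\{\rho_a,1/\kappa_o\}$ is a fractional matching. Put $g_{ao}=(\kappa_o-\kappa_a)^+$. Then
$$q_ad(a,o)\le \frac{2Tg_{ao}}u+\frac{\hat d(a,o)}{\rho_a},\qquad\sum x_{ao}\frac{\hat d(a,o)}{\rho_a}\le\gamma T.\tag{2}$$

Suppose first that $\sum x_{ao}g_{ao}\ge10u$. Delete the pairs at $a_0$ and those with $\hat d(a,o)/\rho_a>Tg_{ao}/u$. This loses at most $2u$ of the sum. Hence the remaining pairs contain an integral matching with total gain $\sum g_{ao}\ge2u$. By (2), a minimal such matching costs $O(T)$. Performing its replacements makes room for the load of $a_0$.

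Now suppose that $\sum x_{ao}g_{ao}<10u$. For $a\in I$, let $m_a$ be the load that $\pi$ ships along pairs outside the fractional matching. Then
$$1-\sum_ox_{ao}=s_a+\rho_am_a+\sum_o\pi_{ao}(\rho_a-1/\kappa_o)^+\le s_a+\rho_am_a+\rho_a\sum_ox_{ao}g_{ao}.\tag{3}$$
These quantities sum to $O(1)$. Likewise, $x$ leaves at most $2\delta+\gamma$ of $J$ uncovered. Also $\sum x_{ao}(1/\rho_a-1/\rho_o)^+\le2\gamma u$.

Write $x$ as an average of integral matchings and apply Markov's inequality. We obtain a matching that costs $O(T)$, misses $O(1)$ members of $I\cup J$, and satisfies $\sum(1/\rho_a-1/\rho_o)^+=O(\gamma u)$.

Consider closing $A$ and opening $O$, where $I\subseteq A\subseteq\mathcal A$ and $J\subseteq O\subseteq\mathcal O$. Assume $A\cup O$ differs from the set of matched facilities in $O(1)$ elements. The capacity of $O$, plus the spare capacity in $Y\setminus A$, minus the load of $A$, is at least
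$$\sum_{i\in Y}\frac{s_i}{\rho_i}+\sum_{o\in O}\frac1{\rho_o}-\sum_{a\in A}\frac1{\rho_a}\ \ge\ \bigl(1.8-|A|+|O|\bigr)u.\tag{4}$$
If $|A|-|O|=1$, the change is therefore feasible. It costs $O(T)$, since all load not moved along the matching can go through $v$.

Start with the matched facilities together with $I\cup J$, and change one element at a time. If $|A|-|O|\le0$, move towards $(\mathcal A,J)$. There the capacity balance is at most $\delta u$, because all but $\delta u$ of the inflow of $Y$ comes from $\mathcal A$. So (4) shows that we meet the difference $1$ on the way.

If $|A|-|O|\ge2$, move towards $(I,\mathcal O)$. Either we meet the difference $1$, or $|I|-|\mathcal O|\ge2$. In the latter case close $I$, open $\mathcal O$, and ship the loads of $I$ along $\pi$ wherever the sink is now open. By the bound on (3), this costs $O(T)$.

An amount $e\le\delta u$ may remain. One of its pairs $(a,o)$ has reduced length at most $\gamma T/e$. Then $1/\kappa_o\le\rho_a+\gamma/e\le1/e$, so this single facility serves the remainder at cost $O(T)$. ∎

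We now measure distance in the local unit of capacity. Let $d_c$ be the shortest-path metric for the edge lengths $d(x,y)/\min\{\rho_x,\rho_y\}$. As $\rho$ is $(1/T)$-Lipschitz,
$$d(x,y)\le\rho_x\,d_c(x,y)\,e^{d_c(x,y)/T}.\tag{5}$$
Write $P=P_T$ for the metric $d_c$, and $\|a\|=P(a)+P(-a)$.

Call a facility *giant* if $\rho_i\kappa_i>4$, and *ordinary* otherwise. Let $y$ be the indicator of the ordinary members of $S^*$, and put
$$\mu=\rho\omega-b-\mathbf 1_{\rm giant},\qquad t_0=\delta T/3.$$
The vector $\mu$ is known to the algorithm.

**Corollary 4.2.** *Only $O(B/T)$ giants are closed in $S^*$. There is a vector $0\le s^*\le s$, with mass below $1.9$ on every $d_c$-ball of radius $t_0$, such that $\|\mu+s^*-y\|=O(B)$.*

*Proof.* Repeatedly remove a minimal set of facilities that has waste at least $1.9$ and lies in some ball $B[v,\delta T\rho_v]$. Let $s^*$ be the remaining waste. By stability and Lemma 4.1, the pairs meeting a removed set have reduced cost above $\gamma T$.

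A removed set has waste below $12$, unless it is a single facility $i$ with $s_i\ge10$. In that case short pairs bring less than $3/\rho_i$ to $i$, as otherwise $i$ could take over the loads of two sources. So its pairs have reduced cost $\Omega(Ts_i)$.

Hence the removed waste is $O(B/T)$. This includes all closed giants. Finally, $\|\rho\omega-\rho q\|\le4B$, because $\varphi\rho$ is 2-Lipschitz for $d$ whenever $\varphi$ is a test function of $P$. ∎

## 5 Flows modulo one

Corollary 4.2 says that $\mu$ is close to an integer vector, up to a locally bounded error. This section finds such a vector.

**Theorem 5.1.** *One can compute an integer vector $\nu_0$ and a vector $s_0\ge0$, with mass $O(1)$ on every $d_c$-ball of radius $t_0/4$, such that $\|\mu+s_0-\nu_0\|=O(B)$.*

### 5.1 Hints and rigidity

Scale so that $B$ and $T$ are polynomially bounded and at least a large constant times $n^2$. Join the points of $X$ by edges of length $d_c$, omitting those longer than $2T$. Join a new point $\infty$ to all of them by edges of length $T$. Round the lengths up to positive integers and subdivide into unit edges. Call the resulting graph $G=(V,E)$. In this section, $d$ denotes graph distance.

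For a flow $f$, let $\partial f$ be its net outflow and $|f|=\sum_e|f_e|$. Congruences are modulo one. A pair $(x,s)$ of nonnegative edge and vertex weights is *admissible* for $\mu$ if some flow has $|f_e|\le x_e$ and $\partial f\equiv\mu+s$. Flow values can always be reduced to $[-\frac12,\frac12]$. Consequently, moving arbitrary amounts within a connected subgraph costs at most its number of edges.

Corollary 4.2 gives an admissible *target* $(x^*,s^*)$ with $\sum_ex^*_e=O(B)$, for a suitable $s^*(\infty)\in[0,1)$.

We apply Proposition 2.5 and call the queried point $(\bar x,\bar s)$ the *hint*. Whenever we compute a linear inequality valid for the target, we may assume that the hint satisfies it, since otherwise we return it. All such inequalities below have polynomial encoding length. In particular, the hint is nonnegative and $\sum_e\bar x_e=O(B)$. Also, $\bar s$ is supported on $X\cup\{\infty\}$ and has mass at most $2$ on each $d_c$-ball of radius $t_0$.

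Put $\Lambda=10^5$, $\varepsilon=1/(168\Lambda)$ and $\theta=\varepsilon/(156\Lambda)$. Let $\eta$ be a sufficiently small constant.

Let $D\ge0$ be an integer-valued 1-Lipschitz function. A pair $(v,r)$ with integer $r\ge1$ is *below* $D$ if $\Lambda r\le D(v)$. Its *cone* is $h_{v,r}=(r-d(v,\cdot))^+$. A vector $\sigma$ is *$\varepsilon$-small below $D$* if $P_{h_{v,r}}(\sigma)\le\varepsilon r$ for all these pairs.

The basic fact is that a locally small vector cannot approximate an integer vector much better than zero does.

**Lemma 5.2.** *Let $\sigma$ be $\varepsilon$-small below $D$, with $\sigma\le3/4$ wherever $D>0$. Then $P_D(z)\le38\Lambda P_D(z-\sigma)$ for every integer vector $z$.*

*Proof.* Take an optimal matching $M$ for $Z=P_D(z)$. Spread its cost as a measure $g$ on the vertices. A matched pair puts one unit on each vertex of its shortest path except the first. A discarded unit at $v$ puts $D(v)$ on $v$.

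Call $(v,r)$ *dense* if $3\Lambda r\le D(v)$ and $g(B[v,r])\ge r/2$. Greedily select disjoint dense balls $B[v_j,r_j]$ by decreasing radius, and put $h=\max_jh_{v_j,3r_j}$. Then $h\le D$ and $\sum r_j\le2Z$. Moreover, $h(v)\ge r$ for every dense pair.

Truncate a test function $\varphi\le h$ by the successive partial maxima of these cones. The increments are 2-Lipschitz, and each is bounded by one cone. Thus $P_h(\sigma)\le12\varepsilon Z$.

Let $M'$ be optimal for $P_h(z)$. From a positive unit at $v$ that $M'$ discards, follow the walk alternating between $M$ and $M'$. It ends at a negative unit unused by $M'$, or at a positive unit discarded by $M$. In the first case, let $\ell$ be the minimum of its length and $D(v)$. In the second, let $\ell=D(v)$. Distinct walks use distinct units. Hence $Z$ is at most the length of $M'$ plus the sum of these $\ell$.

Put $r=\lfloor\ell/(3\Lambda)\rfloor$, and suppose $r\ge1$. If the walk has fewer than $r$ steps, its final discard makes $(v,r)$ dense. Otherwise, either half of its first $r$ steps belong to $M'$, or $(v,r)$ is dense. In all cases, $r$ is at most $h(v)$ plus twice the $M'$-length of the walk.

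Testing with the indicator of $\{z\ge1,D\ge1\}$ shows that there are at most $4P_D(z-\sigma)$ positive units with $D>0$. Altogether,
$$Z\le7\Lambda P_h(z)+12\Lambda P_D(z-\sigma)\le19\Lambda P_D(z-\sigma)+84\Lambda\varepsilon Z.$$
The last term equals $Z/2$. ∎

For a vertex set $Y$, let $x(Y)$ be the weight of the edges meeting $Y$.

**Lemma 5.3.** *Suppose a known linear map sends the target to a pair admissible for $\mu'$ on some graph, and sends the hint to $(x,s)$. Let $\sigma\equiv\mu'$ with $|\sigma|\le1/2$. Assume that*
$$x(B(v,r))+r\,s(B(v,r))\le2\theta r\quad\text{for all $(v,r)$ below $D$.}$$
*Then, unless we find a violated inequality, $\pm\sigma$ are $(\varepsilon/2)$-small below $D$, and*
$$P_D(\pm\sigma)\le39\Lambda\bigl(x(\{D>0\})+\langle D,s\rangle\bigr).\tag{6}$$

*Proof.* Suppose $\pm\sigma$ are $\varepsilon$-small below a function $h$. For an admissible pair $(x',s')$ with flow $f$, the vector $z=\sigma+s'-\partial f$ is integral. Applying Lemma 5.2 to $\pm z$ gives (6) for $h$ and $(x',s')$. This is a computable linear inequality, so we may assume it for the hint.

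Apply this to the cones of the pairs below $D$, by induction on $r$. Every pair below such a cone is itself below $D$ and has a smaller radius. We obtain $P_{h_{v,r}}(\pm\sigma)\le78\Lambda\theta r=\varepsilon r/2$. Finally, take $h=D$. ∎

### 5.2 Removing concentrations of the hint

We next modify the instance until Lemma 5.3 applies. A *shortcut* is a new path between two vertices of $V$. For $E_0\subseteq E$, let $d_0$ be the distance in $G$ when the edges of $E_0$ have length zero. Put $W=768$.

**Lemma 5.4.** *Unless we find a violated inequality, we can add shortcuts to $G$ and compute a vector $\mu^*$ on $V$, a vertex set $H$, and a set $E_0$ of $O(B)$ edges, with the following properties.*

*(a) We have $\mu-\mu^*\equiv\partial g$ for a flow with $|g|=O(B)$.*

*(b) A known linear map, which leaves $s$ unchanged, sends the target to a pair admissible for $\mu^*$. The image $x$ of the hint has $x(B(v,r))\le\theta r$ below $\min\{\operatorname{diam},d(\cdot,H)\}$.*

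*(c) The $d_0$-distance between the ends of a shortcut is at most $W$ times its length.*

*(d) The set $H$ is covered by connected subgraphs of total size $O(B)$. Each contains a vertex $v\in V$ whose $d_0$-ball of some radius $r_v$ has $\bar s$-mass above $\eta$, and $\sum r_v=O(B)$.*

*Proof.* **The construction.** A *link* is an edge of $G$ or an entire shortcut. The current weights $x$, initially $\bar x$, are constant along links. The members of $H$ are called *hubs*, and each is either active or frozen.

We process the levels $t=1,8,64,\dots$ up to the first one above $4|V|$. At level $t$ we maintain
$$x(B(v,r))\le\theta r\quad\text{for all $(v,r)$ below }\min\{t,d(\cdot,H)\}.\tag{7}$$

To establish (7), make violating centers active hubs, in order of increasing $r$. Each new hub *charges* the weight of its ball, which exceeds $\theta\max\{1,t/(8\Lambda)\}$.

Join active hubs at distance at most $20t$, and call the resulting components *clusters*. For a cluster $C$, let $a_j$ be the weight of the edges whose farther end has distance $j$ from $C$. Apply the first of the following rules that fits.

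1. If $C$ is within $20t$ of a frozen hub, or its $3t$-neighborhood has $\bar s$-mass above $\eta$, freeze $C$.
2. If $\sum_{t<j\le8t}a_j>\eta t$, keep $C$ active and let it charge this weight.
3. Collapse $C$ as described next, and remove it from $H$.

Rule 2 cannot apply at the last level.

For a collapse, choose $R\in[2t,8t]$ maximizing $\sum_{j\le R}a_j-\eta R$. Then $R\le3t$ and
$$\sum_{R<j\le R+r}a_j\le\eta r\qquad(r\le5t).\tag{8}$$
Let $U=\{v\in V:d(v,C)\le R\}$, and let $c\in U$ be an end of a link containing a hub of $C$. Move all of $\mu|_U$ to $c$, obtaining $\mu'$. Set $x$ to zero on all links with both ends in $U$.

Then join $c$ to each other $v\in U$ by a shortcut of length $\lceil t/128\rceil$. Its weight per edge is $s(v)$ plus the weights of the links from $v$ to $V\setminus U$. By (8), these new weights sum to at most $2\eta$.

This map is linear. It preserves admissibility, since the new shortcuts carry the boundary flows and $s|_U$ to $c$.

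**The invariant.** Consider a ball as in (7) after the collapse. If it avoids the new vertices and the $R$-neighborhood of $C$, the previous bound applies to it.

Otherwise, its old edges beyond distance $R$ weigh at most $2\eta r$ by (8). All its remaining weight lies on new shortcuts or on links leaving $U$. These links have total weight at most $3\eta$, and the ball meets at most $4r$ edges of each. So its weight is at most $14\eta r\le\theta r$. This proves (b).

**The charges.** An edge is charged at most once by a hub, because later hubs are far from the existing ones. It is charged at most once under Rule 2. Indeed, at every later level $t$ it lies within $t$ of its cluster, until a collapse sets its weight to zero.

A cluster at level $t$ contains a new hub or a cluster that stayed active at level $t/8$. Its accumulated charges are therefore at least $\max\{\theta,\eta t/8\}$. Its collapse creates weight at most $2\eta\lceil t/128\rceil$, which is at most a quarter of these charges. Hence all charges, and all weight ever present, total $O(B)$.

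Maintain for each cluster a *skeleton*, that is, a connected union of links containing its hubs and $c$. Each new hub and each merger at level $t$ adds $O(t)$ edges, which the charges pay for. So the skeleton sizes and the levels of all collapsed and frozen clusters sum to $O(B)$.

**Proof of (a).** Take the difference of the flows before and after a collapse. It shows that $(x'',0)$ is admissible for $\mu-\mu'$, where $x''$ consists of the erased weights and the new ones.

Let $D=\min\{t,d(\cdot,C\cup\{c\})\}$ in the new graph. A ball below $D$ avoids $c$. If its old part has positive $x''$-weight, this part lies in a ball to which (7) applied. So its $x''$-weight is at most $\theta r+8\eta r$, and Lemma 5.3 applies.

As $U$ lies within $3t$ of $C$, inequality (6) and duality route $\mu-\mu'$ modulo one to $C\cup\{c\}$ at cost $O(\sum_ex''_e)$. The remaining amounts have an integer sum and cancel along the skeleton. Summing over all collapses gives (a).

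**Proof of (c) and (d).** We ensure inductively that the ends of each shortcut of level $t$ have $d_0$-distance at most $6t$. When a cluster is collapsed or frozen, add to $E_0$ a $d_0$-shortest path for each link of its skeleton. This takes $O(B)$ edges overall.

The *width* of a component of $E_0$ is the highest earlier level at which one of its vertices served as $c$, or zero if there is none. During level $t$, all widths are at most $t/8$.

Suppose some $v\in U$ has $d_0(c,v)>6t$. Take a path of length at most $3t$ from the skeleton to $v$, using only older links. Shorten it so that it visits each component of $E_0$ once, and let $w$ be the sum of their widths. Each shortcut on it has an end at its own center. So the path can be realized by at most $3t+12w$ new edges of $E_0$.

It follows that $w>t/4$. Add these edges, of which there are at most $24w$. The components merge, and the sum of all widths falls by at least $w-t/8\ge w/2$. This sum grows by at most $t$ per collapse. Hence $|E_0|=O(B)$, and (c) holds.

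Finally, induction on the level shows that $r_v=23Wt$ works for a cluster frozen at level $t$. This proves (d). ∎

### 5.3 Proof of Theorem 5.1

**Choosing where to leave remainders.** In the original graph $G$, start with $\Gamma=\{\infty\}$. For $r=0,1,\dots$, add any $v\in X$ with $\bar s(B[v,r])>\eta$ and $d(v,\Gamma)>2r$. The chosen balls are disjoint, so each $d_c$-ball of radius $t_0/4$ contains $O(1)$ points of $\Gamma$. Moreover, in $G$,
$$\bar s(B[v,r])>\eta\ \Longrightarrow\ d(v,\Gamma)\le5r.\tag{9}$$

Now work in the graph with shortcuts, and start with $\Gamma^+=\Gamma\cup H$. For $r=1,2,\dots$, add any $v\in V$ with $\bar s(B[v,r])>\eta$ and $d(v,\Gamma^+)>\Lambda r/8$. Put $D=d(\cdot,\Gamma^+)$. Recentering a ball at a point of $V$ shows that
$$\bar s\bigl(B(v,2D(v)/\Lambda)\bigr)\le\eta\quad\text{for all }v.\tag{10}$$

We claim that $O(B)$ edges connect all of $\Gamma^+$ to $\Gamma$. Consider a vertex added to $\Gamma^+$ with radius $r$. Its $G$-ball of radius $2Wr$ contains at least $Wr$ edges of $E_0$. Otherwise (c) would put mass above $\eta$ into that ball, contradicting (9). These $G$-balls are disjoint, so the radii sum to $O(B)$.

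Together with (d), it remains to connect the centers of $d_0$-balls that have mass above $\eta$ and total radius $O(B)$. Select disjoint ones greedily by increasing radius. By (9), a selected ball of radius $r$ containing $m$ edges of $E_0$ is connected to $\Gamma$ by $5(r+m)$ edges. Any other ball of radius $r$ is connected to a selected one by $E_0$ and $2r$ further edges. This proves the claim.

**Two estimates.** Let $\sigma\equiv\mu^*$ with $|\sigma|\le1/2$. By (b), (10) and Lemma 5.3, $\pm\sigma$ are $(\varepsilon/2)$-small below $D$. By (a), some flow $f$ with $|f|=O(B)$ makes $z=\sigma+s^*-\partial f$ integral.

Lemma 5.2 gives $P_D(-z)=O(B)$, and hence $P_D(-\sigma-s^*)=O(B)$. Each test function yields a linear inequality, so we may assume
$$P_D(-\sigma-\bar s)=O(B).\tag{11}$$

Next we bound $Z=P_D(\sigma)$. Compute an optimal test function $\varphi$, and a flow $g_0$ with $|g_0|=Z$ and $\sigma\le\partial g_0$ outside $\Gamma^+$. Put
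$$\Gamma^*=\{v:\ s^*(B(v,D(v)/\Lambda))>\varepsilon/2\},\qquad D^*=\min\{D,d(\cdot,\Gamma^*)\}.$$
Lemma 5.2 applies to $\sigma+s^*$ below $D^*$. It gives $P_{D^*}(z)=O(B)$, and thus $P_{D^*}(\sigma)=O(B)$. So $\varphi'=\min\{\varphi,2\Lambda d(\cdot,\Gamma^*)\}$ satisfies $\langle\varphi',\sigma\rangle=O(B)$.

The difference $\varphi-\varphi'$ is nonnegative and $(2\Lambda+1)$-Lipschitz. It vanishes at $v$ unless $s^*(B(v,2D(v)/\Lambda))>\varepsilon/2$. Therefore
$$Z\le O(B)+\frac{4\Lambda+2}{\varepsilon}\sum_e|g_0(e)|\sum_{v\in e}s^*\bigl(B(v,2D(v)/\Lambda)\bigr).$$
This inequality is linear in $s^*$, so we may assume it for $\bar s$. By (10), its last term is then at most $Z/2$. Hence $Z=O(B)$.

**The flow.** By duality, the cheapest flow $f_0$ with $\sigma\le\partial f_0\le\sigma+\bar s$ outside $\Gamma^+$ costs at most $Z+P_D(-\sigma-\bar s)$. By (11), this is $O(B)$.

Move the remainders from $\Gamma^+$ to $\Gamma$ along the connecting edges, and add the flow $g$. Replace each shortcut by a $d_0$-shortest path, and reduce modulo one. We obtain a flow in $G$ of cost $O(B)$ whose net outflow is congruent to $\mu+s_0$, where $0\le s_0\le\bar s+\mathbf 1_\Gamma$. It can be taken constant along subdivided edges, so it defines the required $\nu_0$ on $X$. ∎

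## 6 From flows to slots

The vector $\nu_0$ may be negative, and it may have units to which no facility of $S^*$ corresponds. One lemma repairs both defects. Distances in this lemma refer to $d_c$.

**Lemma 6.1.** *Let $M$, $c\le1/2$ and $t/T\le1$ be positive constants. Let $\nu$ be integral, and let $s\ge0$ have mass at most $M$ on balls of radius $10t$. One can compute an integer vector $0\le Q\le\nu^+$ such that*
$$P(\nu-Q-y')=O\bigl(P(\nu-s-y')\bigr)\quad\text{for all integral }y'\ge0.$$
*Each unit of $Q$ owns a separate portion of $s$, of mass $1-c$ and within distance $t$.*

*Proof.* Repeatedly choose a point $x$ with $(\nu-Q)(x)\ge1$ and a radius $r\le t$ such that $B[x,r]$ has unowned mass at least $1-c$. Take $r$ as small as possible. Add $x$ to $Q$ and give it mass $1-c$ from this ball.

For the analysis, subdivide the complete graph on $X$ into edges of a common tiny length $h$. Put $Z=P(\nu-s-y')$. Write $\nu-s-y'\le\partial f+e$ with $e\ge0$ and $h|f|+Te(X)=Z$. Let $g(Y)$ be the part of this cost that lies inside $Y$.

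For a sufficiently small constant $\zeta$, let $N=\{v:g(B[v,t])\ge\zeta t\}$. Double counting shows that the $s$-mass within $3t$ of $N$ is $O(Z/T)$.

Partition the vertices outside $N$ into as few sets $Y$ as possible, subject to
$$\operatorname{diam}Y\le\min\bigl\{t/10,\ (4/c)\,2^{Q(Y)}g(Y)\bigr\}.$$
Singletons qualify. For sets of diameter at most $t$, the second bound implies the first, since $g(Y)<\zeta t$ and $Q(Y)\le2M$.

Let $Y$ be a part farther than $t$ from $N$. The flow across its boundary is below $c/2$, or else we could merge $Y$ with all adjacent parts. Every unit of $Q$ within $\operatorname{diam}Y$ of $Y$ lies in $Y$, or else we could merge the two parts concerned.

Put $z=\nu-Q-y'$, and suppose $z(Y)\ge1$. Then $Y$ contains a point that was eligible throughout the greedy procedure. Once the radii exceeded $\operatorname{diam}Y$, less than $1-c$ of the mass in $Y$ was unowned. Thus $s(Y)<(Q(Y)+1)(1-c)$. This gives $z(Y)<1-c/2+\zeta<1$, a contradiction. So $z(Y)\le0$.

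Now let $\varphi$ be a test function. Let $\psi$ be an $O(1)$-Lipschitz function that equals $T$ within $2t$ of $N$ and vanishes beyond $3t$. Then $\langle\min\{\varphi,\psi\},z\rangle=O(Z)$.

The rest, $(\varphi-\psi)^+$, is supported on parts with $z(Y)\le0$. Subtracting its minimum on such a part cannot decrease its product with $z$. Since $z\le s+\partial f+e$, the part then contributes $O(\operatorname{diam}Y+g(Y))=O(g(Y))$. These terms sum to $O(Z)$. ∎

From now on, balls refer to $d$ again. Put $r_0(x)=10^{-4}\delta T\rho_x$. A *bump* is a function
$$\chi_{x,R}=\min\{1,(2-d(x,\cdot)/R)^+\},\qquad r_0(x)\le R\le100r_0(x).$$
It is $O(1/T)$-Lipschitz for $d_c$, and its support lies in a $d_c$-ball of radius $t_0/8$.

**Proposition 6.2.** *One can compute an integer vector $\nu\ge0$ and a vector $e$ with*
$$P(\nu-y)=O(B),\qquad\|\mu+e-\nu\|=O(B).$$
*Every bump $\chi$ has $\langle\chi,e\rangle\ge-0.04$, and $e^-$ has mass $O(1)$ on its support.*

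*Proof.* Corollary 4.2 and Theorem 5.1 give $P(-\nu_0-s^*)=O(B)$. Linear programming therefore finds $s_1\ge0$, with mass at most $2$ on $d_c$-balls of radius $t_0$, such that $P(-\nu_0-s_1)=O(B)$.

Apply Lemma 6.1 to $-\nu_0$ and $s_1$, with $y'=0$. It gives a locally bounded $Q_1$ with $P(-\nu_0-Q_1)=O(B)$. Cancel or discard the negative units of $\nu_0+Q_1$ accordingly. This yields an integral $\nu_1\ge0$ with $\|\mu+s_2-\nu_1\|=O(B)$, where $s_2=s_0+Q_1$.

It follows that $P(\nu_1-s_2-y)=O(B)$. Apply the lemma to $\nu_1$ and $s_2$, and set $\nu=\nu_1-Q$ and $e=s_2-Q$. A bump meets $O(1)$ units of $Q$. Each contributes at least $-c-O(t/T)$ together with the mass it owns. So it suffices to take $c$ and $t/T$ small. ∎

## 7 Clustering with slots

Place $\nu(x)$ slots at each point $x$. An ordinary facility may use such a slot at the cost of their $d_c$-distance, provided this is at most $T$. It also has a private slot of cost $T$.

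We further allow *menus*. A menu is a slot with its own list of facilities, all at one location, with arbitrary capacities and costs. Each giant is a menu with one free entry.

### 7.1 Local search

**Lemma 7.1.** *For any collection of these slots, ordinary facilities and menus, the assignment cost plus $F(S)$ can be minimized within a constant factor in randomized polynomial time. This remains true if $d$ is decreased.*

*Proof.* Let $C$ and $F$ be the optimal assignment and matching costs for the current set $S$. We run local search on $C+LF$, for a large constant $L$. A move is either a pivot, or it opens at most one facility and closes at most one. We accept only improvements by an inverse polynomial fraction, using Lemma 3.1 with scaled slot costs. As we test polynomially many moves below, the resulting errors can be absorbed, and we omit them.

Compare $S$ with an optimum $\tilde S$ of costs $\tilde C$ and $\tilde F$. The components of the symmetric difference of the two slot matchings can be *flipped* independently. A component $p$ has cost $\ell_p=F_p+\tilde F_p$. Flipping it closes at most one facility $a$ and opens at most one facility $o$.

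Let $C_2$ be a large constant. If $p$ has two ordinary ends $a,o$ and $\ell_p>C_2T$, give $o$ its private slot in the comparison solution. This raises $\tilde F$ by at most $(F+\tilde F)/C_2$ in total. Afterwards, (5) gives
$$\kappa_ad(a,o)\le C_1\ell_p,\qquad C_1=4e^{C_2},$$
for every component with two facility ends.

For each component, let $q$ be the current load of $a$ and $\tilde q$ the comparison load of $o$. A missing end has load zero. In the comparison assignment, redirect $\min\{q,\tilde q\}$ from $o$ to $a$. This costs at most $C_1\ell_p$.

Decompose the difference of the two assignments into cycles and paths. Cycles, and paths ending at open facilities, cannot lower $C$. The paths ending at one $o$ can be applied together with the flip of its component. Summing these moves gives
$$C\le\tilde C+L\tilde F+2C_1(F+\tilde F).\tag{12}$$

A component with $q\le\tilde q$ can be flipped alone. The other components are *sources*, with surplus $q-\tilde q$ at $a$. Their surpluses can be shipped along a forest at cost at most $Y=C+\tilde C+C_1(F+\tilde F)$. The *sinks* of this forest are components with $\tilde q>q$ and common facilities with spare capacity.

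Root each tree at a sink. For each sink $t$, treat its children as in [21].

- Take all children that send at least half of their surplus to $t$. Flip them, their children, and $t$ in one pivot at $t$.
- Order the other children $a_1,\dots,a_m$ by increasing flow to $t$. Flip each $a_j$ and its children in a pivot at $a_j$. For $j<m$, forward its flow to $t$ to the children of $a_{j+1}$, which are flipped too. For $j=m$, flip and use $t$.

Each source is flipped once and each sink at most four times. The shipments through the pivots cost at most $3Y$. Local optimality and (12) now give
$$LF=O\bigl(L\tilde F+\tilde C+C_1(F+\tilde F)\bigr),$$
with a constant independent of $L$ and $C_2$. Choose first $C_2$ and then $L$ large enough to absorb the multiples of $F$ on the right. Together with (12), this proves the lemma. ∎

### 7.2 Facilities without a slot

By Proposition 6.2, all but $O(B/T)$ slots can be matched to ordinary members of $S^*$ at cost $O(B)$. Let $A$ be the set of unmatched ordinary members. Then
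$$\nu(X)+|A|+\#\{\text{giants}\}=|S^*|+O(B/T).\tag{13}$$
The set $A$ may be large, so we have to locate it.

Let $L(v,r)$ be the optimum in Lemma 7.1 when a client $x$ may be discarded for $(r-d(x,v))^+$. Discarding is modeled by an additional free facility. Facilities outside $B(v,r)$ are not needed for this optimum, and $L(v,r)$ is nondecreasing in $r$.

Let $\tau$ be a sufficiently small constant multiple of $T$. For each $v$, approximate $L(v,r)$ for $r=2^jr_0(v)$, until $r$ exceeds $\operatorname{diam}X+\tau$. Let $r(v)$ be the first radius at which the computed value is at least $\tau$.

If no such radius exists, the last computed solution serves all clients, uses no private slot, and costs less than $\tau$. Stability and (13) then give $|A|=O(B/T)$, and we select no balls.

Otherwise, scan the points by increasing $r(v)$. Select $v$ if it is farther than $4r(v)$ from all points selected before. The balls $B(v,2r(v))$ around selected points are disjoint. In each selected ball $B(v,r(v))$ that meets $A$, *designate* one member of $A$.

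**Lemma 7.2.** *Only $O(B/T)$ selected balls miss $A$, and only $O(B/T)$ members of $A$ are not designated.*

*Proof.* Define a measure $w$ of total mass $O(B)$ as follows. At both ends of each assignment of $S^*$ put its cost. At both ends of each pair of its comparison plan put its reduced cost, and at both ends of each matching edge put its $d_c$-length. Finally, put $T$ on each unmatched slot and each closed giant.

If a selected ball misses $A$, then $w(B(v,r(v)))\ge L(v,r(v))=\Omega(\tau)$. This proves the first assertion.

Let $A^+$ be the multiset consisting of $A$ and the centers of these balls. Let $m(o)$ be the distance from $o\in A^+$ to its nearest other member. An undesignated $o\in A$ has $m(o)\le5r(o)$. Corollary 4.2 and Proposition 6.2 give
$$\|\mathbf 1_{A^+}+e-s^*\|=O(B).\tag{14}$$

Call $o$ *crowded* if $m(o)\le20r_0(o)$. Then the bump $\chi_{o,20r_0(o)}$ has product at least $2-0.04-1.9$ with the vector in (14). So a maximal family of such bumps with disjoint supports has $O(B/T)$ members. Enlarge their radii to $100r_0$ and test (14) with their maximum. This shows that only $O(B/T)$ points are crowded.

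Call $o\in A$ *good* if it is not crowded and
$$w\bigl(B(o,m(o)/2)\bigr)\le\tau,\qquad\langle\chi_{o,r_0(o)},s^*\rangle\ge0.92.$$
These balls are disjoint and contain the supports of these bumps. By (14), all but $O(B/T)$ members of $A^+$ are good.

We claim that no good undesignated $o$ has another good point $b$ within distance $2m(o)$. The claim implies that the nearest neighbors of the good undesignated points are distinct and not good. This will finish the proof.

Suppose that $o$ and $b$ exist, and put $r=m(o)/10$. Then $2r_0(o)<r\le r(o)/2$, so $L(o,r)<\tau$. Take an optimal local solution, and place the load of $o$ in $S^*$ on a temporary copy of $o$.

Consider an ordinary facility of the local solution that is not among the matched facilities of $S^*$. Its alternating path in the two slot matchings ends at a matched facility of $S^*$ unused by the local solution. Indeed, $B(o,m(o)/2)$ contains no unmatched slot. These paths have total length at most $2\tau$.

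For each path, let both solutions use the end with the larger capacity. By (5), this costs $O(\tau)$. No giant nearby is closed, so every facility of the local solution is now open in the modified $S^*$.

Decompose the difference of the two assignments into paths. Apply those paths from the temporary copy that stay in $B(o,r/2)$ and end at a facility. Each other path from the copy leaves this ball or ends with a discard inside it. It therefore accounts for cost at least $r/2$ per unit. So the load left on the copy is $q=O(\tau/r)$.

Ship this load, at cost $O(\tau)$, to a fictitious facility $a_0$ of capacity $q$ located at $b$. Since $\rho_b\le\rho_o+20r/T$, we have $\rho_bq\le0.01$. Thus $a_0$ is small and has waste at least $0.99$. The new solution has as many facilities as $S^*$.

Let $Y$ consist of $a_0$ and the facilities in the support of $\chi_{b,r_0(b)}$. Their waste is at least $1.9$.

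To obtain a comparison plan, add the reversed load changes to the old plan and decompose into paths. If such a path is not a single old pair, each of its old pairs has an end in $B(o,m(o)/2)$. Hence the new pairs meeting $Y$ have reduced cost $O(\tau)\le\gamma T$.

Lemma 4.1 now closes $a_0$ and reduces the number of facilities at cost $O(T)$. This contradicts stability. ∎

### 7.3 Proof of Theorem 2.2

Give private slots to the undesignated members of $A$. By Lemma 7.2, $S^*$ then has value $O(B)$ in the slot problem with one additional free facility per selected ball. It remains to approximate this problem.

Let $U_v=B(v,\xi r(v))$, with a common $\xi$ uniform in $[1,2]$. Reroute each assignment that crosses the boundary of $U_v$ through $v$. An assignment of length $\ell$ crosses it with probability at most $\ell/r(v)$, and at most two balls are relevant to it. So the expected cost grows by a constant factor.

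Similarly, (5) shows that a matching edge of $d_c$-length $\ell$ is cut with probability $O(\ell/T)$. We replace each cut edge by a private slot. Thus some $\xi$ preserves the value $O(B)$. We try all the polynomially many partitions that arise.

Let $N_v$ be the number of clients in $U_v$. For each $q\in\{0,\dots,n\}$, consider the instance inside $U_v$, with $(q-N_v)^+$ additional clients at $v$ and a free facility of capacity $(N_v-q)^+$ at $v$. Try every choice of the one free ordinary facility, and apply Lemma 7.1. Let $h_v(q)$ be the best value found for any $q'\ge q$.

Replace $U_v$ by $N_v$ clients at $v$ and a menu that offers capacity $q$ at cost $h_v(q)-h_v(0)$. The rerouted solution shows that this instance has value $O(B)$, and that $\sum_vh_v(0)=O(B)$. Apply Lemma 7.1 once more, and insert the stored solutions for the chosen menu entries.

The resulting solution serves all clients at cost $O(B)$ and uses $O(B/T)$ private slots. There are at most $|A|+O(B/T)$ selected balls. By (13), it therefore opens at most $|S^*|+O(B/T)$ facilities. ∎

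## 8 Balanced least-squares clustering

*Proof of Corollary 2.3.* Give each point mass $k/n$, and normalize OPT accordingly. Solve the natural relaxation with sites at data points, in which a site opened to extent $y_i$ receives mass $y_i$ and at most a fraction $y_i$ of each point. Its value is $O(\mathrm{OPT})$.

Let $c_j$ be the average squared distance paid by point $j$. Following [17], scan the points by increasing $c_j$. Make $j$ a representative unless an earlier one lies within $\sqrt{8c_j}$. By Markov's inequality, the Voronoi cell of each representative contains opening at least $1/2$.

So at cost $O(\mathrm{OPT})$ we can move the data to a measure $\mu$ with $\mu(v)\ge1/2$ at every representative. By flow integrality, its values may be taken as multiples of $k/(2n)$.

Use the shortest-path metric for the edge lengths $\|v-v'\|^2$, with $k$ facilities of capacity one at each representative. The optimum is $O(\mathrm{OPT})$. After scaling, Theorem 2.1 yields a flow $f$ of cost $O(\mathrm{OPT})$ with $\partial f\equiv\mu$. We may take its support to be a rooted forest.

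For each tree, lay its masses along a line in depth-first order. Let $\nu(v)$ count the points of a randomly shifted copy of $\mathbb Z$ in the interval of $v$. Subtrees correspond to intervals. Hence the forest flow $f'$ from $\mu$ to $\nu$ has $|f'_e|<1$ and $\mathbb E|f'_e|\le2|f_e|$. Choose the best shift.

Decompose $f'$ into paths. Cut each path at all interior vertices except its topmost vertex. The pieces have at most two edges, so their total squared-distance cost is $O(\mathrm{OPT})$. The pieces starting at $v$ have mass at most $\mu(v)+1\le3\mu(v)$.

We now interpolate, in the spirit of [22]. From the measure $\beta\mu+(1-\beta)\nu$, move a fraction $\beta/3$ of every piece. This replaces $\beta$ by $2\beta/3$ and covers quadratic Wasserstein distance $O(\sqrt{\beta\,\mathrm{OPT}})$. These distances form a geometric series.

Thus the data can be assigned to the $k$ units of $\nu$ at cost $O(\mathrm{OPT})$, and an optimal assignment is integral. Passing to the anisotropic norms loses at most the factor $\lambda^+/\lambda^-$. ∎

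## 9 Final remarks

We have made no attempt to optimize the constants. Both the ratio and the degree of the running time are very large, so the result is a statement about approximability and not a practical method.

Randomness enters only through the exact matchings in Lemma 3.1. A deterministic algorithm for finding pivots would derandomize all our results.

Two extensions are not covered. One is least-squares clustering with different capacities, since the interpolation in Section 8 needs substantial mass at every location. The other is the presence of distinct lower and upper bounds on the cluster weights.
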